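\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\tO}{\widetilde O}
\newcommand{\one}{\mathbf 1}
\newcommand{\rep}{\mathsf m}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\supp}{\operatorname{supp}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{asm}{Assumption}
\numberwithin{equation}{section}

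\begin{document}

\title[Equidistribution of many-body eigenfunctions]{Equidistribution of eigenfunctions of many-body Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ trapped particles in dimension three or higher, with a non-random interaction such as the Coulomb repulsion, in a common weak Gaussian potential. In the semiclassical limit, with overwhelming probability, every eigenfunction in a given energy range follows the microcanonical distribution on the full $N$-particle phase space, up to an error that is exponentially small in the inverse mean free path. If the mean free path tends to zero slowly, quantum unique ergodicity holds almost surely. This is a semiclassical form of the strong eigenstate thermalization hypothesis. The classical flow is not assumed to be ergodic.
\end{abstract}

\maketitle

\section{Introduction}

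Consider $N\ge1$ quantum particles with positions $x_1,\dots,x_N\in\R^\nu$, $\nu\ge3$, governed by the operator
\begin{equation}\label{P.def}
P=-h^2\Delta+V(x)+\sqrt{gh}\,\sum_{j=1}^N W\Big(\frac{x_j}{h}\Big)
\quad\text{in } L^2(\R^d),\quad d=\nu N .
\end{equation}
The confining potential $V$ is not random and contains the interaction. The guiding example is a system of electrons in a trap in $\R^3$,
\begin{equation}\label{Coulomb}
V(x)=\sum_j|x_j|^2+\sum_{j<k}\frac1{|x_j-x_k|}.
\end{equation}
The perturbation $W$ is a smooth stationary Gaussian field on $\R^\nu$, the same for all particles. Its amplitude in \eqref{P.def} vanishes as $h\to0$, and the resulting mean free path is of order $1/g$.

Let $p=|\xi|^2+V(x)$, and let $\mu_E$ be the \emph{microcanonical measure}, the probability measure on $\Sigma_E=\{p=E\}$ proportional to $\delta(p-E)\,\dd x\,\dd\xi$. Its marginal in $x$ is a multiple of
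\begin{equation}\label{marginal}
(E-V(x))_+^{\frac d2-1}\,\dd x .
\end{equation}
For $d=1$, Mityagin, Siegl and Viola \cite{MSV} showed that \emph{all} rescaled eigenfunctions of a single well resembling $|x|^\beta$ tend to this law, that is, to the density $(1-|x|^\beta)^{-1/2}$, even under irregular perturbations. In \cite[Sec.~5.2]{MSV} this is traced to the uniqueness of the invariant measure on the energy curve. For $d>1$ there is no such uniqueness. The property that all eigenfunctions nevertheless tend to $\mu_E$ is called quantum unique ergodicity \cite{RS}. For interacting particles it is the strong eigenstate thermalization hypothesis \cite{Deutsch,Srednicki}, the standard explanation of why isolated quantum systems reach equilibrium.

We prove that, almost surely, every semiclassical measure $\mu$ of eigenfunctions of \eqref{P.def} at an admissible energy $E$ satisfies
\begin{equation}\label{intro.TV}
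\|\mu-\mu_E\|_{\rm TV}\ls e^{-cg},
\end{equation}
and that $\mu=\mu_E$ if $g\to\infty$ slowly as $h\to0$; see Theorem~\ref{thm:main} and Corollary~\ref{cor:QUE}. No eigenfunctions are discarded, so both bosons and fermions are covered. For \eqref{Coulomb}, every $N$ and all large $E$ are admissible. The theorem also bounds off-diagonal matrix elements and gives thermalization from every initial state in an energy window.

Neither the interaction nor the disorder can be dropped. Without the interaction, the energy of each particle is conserved for every $W$. Without the disorder, \eqref{Coulomb} conserves the angular momentum. The result has limitations: $N$ is fixed, the disorder depends on $h$, the admissible growth of $g$ is not explicit, and we do not decide whether the error in \eqref{intro.TV} is really present for \eqref{Coulomb}.

In the proof, $W$ is viewed as a Bose field, so that each scattering creates or absorbs a quantum. Because of the interaction, scattering of one particle makes the trajectories of \emph{all} particles miss the older quanta. Hence only the youngest quantum can be absorbed. The sign of its age splits an eigenfunction into an outgoing and an incoming part, and these solve a forward and a backward stationary Boltzmann equation.

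Section~\ref{sec:results} contains the statements. They are proved in Section~\ref{sec:proofs} from the estimates collected in Section~\ref{subsec:sum}, which are established in Section~\ref{sec:field}. Earlier work, including the origin of the tools, is discussed in Section~\ref{sec:discussion}.

\subsection{Notation}
We write $a\ls b$ for $a\le Cb$, and $\tO(a)$ for a quantity bounded by $a$ times a power of $|\log h|$. Scalar products are antilinear in the first argument, and $\langle t\rangle=(1+|t|^2)^{1/2}$. The letter $\chi$ without an index denotes a smooth radial cutoff with $0\le\chi\le1$, equal to $1$ on the unit ball and supported in the ball of radius $2$. The Hamiltonian vector field of $p$ is $H_p$, and its flow is $\Phi_t(z)=(x(t,z),\xi(t,z))$. The semiclassical Weyl quantization of $b$ is $b^w$. We use the standard symbolic and functional calculus, the sharp G\aa rding inequality and Egorov's theorem, also for symbols that lose a small power of $h$ with each derivative; see \cite{Zworski}.

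\section{Assumptions and results}\label{sec:results}

We fix a compact interval of energies $I$ and put $E_1=\max I$.

\begin{asm}\label{asm:V}
The potential $V:\R^d\to(-\infty,+\infty]$ has the following properties.
\begin{enumerate}[i)]
\item It is continuous, locally integrable and smooth where it is finite. For some $\alpha_0>0$, we have $V(x)\gs|x|^{\alpha_0}$ for large $|x|$.
\item For each $E\in I$, the set $\{V<E\}$ is non-empty and connected, and $\nabla V\ne0$ on $\{V=E\}$.
\item If $j\ne k$ and $V(x)\le E_1$, then $x_j\ne x_k$ and the $\nu\times\nu$ matrix $V_{jk}(x)=\partial_{x_j}\partial_{x_k}V(x)$ is invertible. \hfill$\blacksquare$
\end{enumerate}
\end{asm}

Condition iii) says that the particles keep apart and do interact. It is void for $N=1$.

\begin{proposition}\label{prop:examples}
Let $V(x)=\sum_jV_1(x_j)+\sum_{j<k}|x_j-x_k|^{-1}$, where the polynomial $V_1$ tends to $+\infty$ at infinity. Then Assumption~\ref{asm:V} holds whenever $\min I$ is large enough.
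\end{proposition}
\begin{proof}
The growth condition follows from the \L ojasiewicz inequality. The Hessian of $|y|^{-1}$ has the eigenvalues $2|y|^{-3}$ and $-|y|^{-3}$, which gives iii). On the connected manifold $\{x_j\neq x_k \text{ for } j\ne k\}$ the function $V$ is smooth, proper and semialgebraic, so it has finitely many critical values. If $E$ exceeds all of them, the gradient flow deforms this manifold into $\{V<E\}$. Hence $\{V<E\}$ is connected.
\end{proof}

\begin{asm}\label{asm:W}
The field $W$ is the convolution of real white noise on $\R^\nu$ with a real function $\phi\in C_c^\infty(\R^\nu)$ such that $\|\phi\|_{L^2}=1$ and $\int\phi\ne0$. \hfill$\blacksquare$
\end{asm}

Almost surely $W$ grows more slowly than any power. Thus $P$, defined as a form sum, is self-adjoint and has discrete spectrum.

\begin{theorem}\label{thm:main}
Under Assumptions~\ref{asm:V} and \ref{asm:W}, there are $C,c>0$, depending only on $V$, $I$ and $\phi$, with the following property. Let $b$ be a real function on $\R^{2d}$, bounded with all its derivatives, and let $G,M\ge1$ and $\eps>0$. Then there are $\eta,h_0>0$ such that for $h\le h_0$ and $1\le g\le G$, with probability at least $1-h^M$,
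\begin{equation}\label{main.est}
\sup_{E\in I}\Big\|\one_{[E-\eta h,E+\eta h]}(P)\,\big(b^w-\mu_E(b)\big)\,\one_{[E-\eta h,E+\eta h]}(P)\Big\|
\le Ce^{-cg}\|b\|_\infty+\eps .
\end{equation}
\end{theorem}

\subsection{Unique ergodicity and thermalization}
By a \emph{sequence of eigenfunctions at energy $E$} we mean normalized eigenfunctions $\psi_h$ of $P$, with $h\to0$ along a subsequence of $\{1/m:m\in\N\}$, whose eigenvalues tend to $E$. Its semiclassical measures are the subsequential limits of $b\mapsto\langle\psi_h,b^w\psi_h\rangle$.

\begin{corollary}\label{cor:QUE}
Let Assumptions~\ref{asm:V} and \ref{asm:W} hold.
\begin{enumerate}[i)]
\item Fix $g\ge1$. Almost surely, every semiclassical measure $\mu$ of every sequence of eigenfunctions at any energy $E\in I$ satisfies $\|\mu-\mu_E\|_{\rm TV}\le Ce^{-cg}$.
\item There is a function $g_*(h)\to\infty$ such that, if $g=g(h)\to\infty$ and $g\le g_*$, then almost surely every such $\mu$ equals $\mu_E$. In particular, $|\psi_h|^2\,\dd x$ converges weakly to the normalized measure \eqref{marginal}.
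\end{enumerate}
\end{corollary}
\begin{proof}
Take real symbols $b_1,b_2,\dots\in C_c^\infty$ which are uniformly dense in $C_0(\R^{2d};\R)$. Part i) follows from the Borel--Cantelli lemma. For ii), apply the theorem to $b_1,\dots,b_m$ with $G=m$, $\eps=1/m$ and $M=3$. Let $h_m\le1/m$ be a strictly decreasing sequence of admissible thresholds, and put $g_*=m$ on $(h_{m+1},h_m]$. The probability of a failure at $h$ is at most $mh^3\le h^2$, so the Borel--Cantelli lemma applies again.
\end{proof}

For $N=1$, $V=|x|^\beta$ with $\beta\in2\N$, and $E=1$, the limit density is proportional to $(1-|x|^\beta)_+^{\nu/2-1}$. This is the counterpart in $\R^\nu$ of the law found in \cite{MSV}.

\begin{corollary}\label{cor:therm}
In Theorem~\ref{thm:main} one can choose $\eta$, and a time $t_0$ independent of $h$, so that the following holds on the event \eqref{main.est}. For every interval $[E,E+\eta]\subset I$, every unit vector $\psi$ in the corresponding spectral subspace of $P$, and every $t_1\ge t_0$,
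\[
\Big|\frac1{t_1}\int_0^{t_1}\langle e^{-\ii tP/h}\psi,b^we^{-\ii tP/h}\psi\rangle\,\dd t-\mu_E(b)\Big|\le Ce^{-cg}\|b\|_\infty+3\eps .
\]
\end{corollary}
\begin{proof}
Decrease $\eta$ so that $\mu_E(b)$ varies by at most $\eps$ on such intervals. For a real $f\in C_c^\infty((-\eta/2,\eta/2))$ with $\|f\|_{L^2}=1$,
\[
\int f(P/h-\alpha)\,b^wf(P/h-\alpha)\,\dd\alpha=\int k(t)\,e^{\ii tP/h}b^we^{-\ii tP/h}\,\dd t ,
\]
where $k=|\hat f|^2/2\pi$ is a probability density. By \eqref{main.est}, the expectation of the left side in any state of the spectral subspace differs from $\mu_E(b)$ by at most $Ce^{-cg}\|b\|_\infty+2\eps$. For large $t_1$, convolution with $k$ changes $t_1^{-1}\one_{[0,t_1]}$ arbitrarily little in $L^1$.
\end{proof}

\section{The proofs}\label{sec:proofs}

Eigenfunctions are negligible on $\{V\ge E_1+1\}$, as shown in Section~\ref{subsec:final}. Everywhere except in that section, we therefore modify $V$ on $\{V>E_1+2\}$, keeping it above $E_1+2$ there, so that it is smooth and constant outside a compact set. Let $P_0=-h^2\Delta+V$ with the modified potential. We consider a sequence $h\to0$ with energies $E_h\to E$ in $I$ and couplings $g_h\to g\ge1$, and we write
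\[
A=(P_0-E_h)/h,\qquad \Sigma=\Sigma_E .
\]

\subsection{Summary of properties of the random field}\label{subsec:sum}

We identify square integrable functions of the rescaled white noise with the symmetric Fock space over $L^2(\R^\nu)$. Let $a_y$ and $a_y^*$ be the annihilation and creation operators, and let $\mathcal N=\int a_y^*a_y\,\dd y$. Put $\phi_y(\cdot)=h^{-\nu/2}\phi((\cdot-y)/h)$, so that $\int\phi_y^2\,\dd y=1$. On random vectors in $L^2(\R^d)$, multiplication by $h^{-1}\sqrt{g_hh}\sum_jW(x_j/h)$ is the operator $\ell+\ell^*$, where
\begin{equation}\label{ell.def}
\ell=\sum_{j=1}^N\ell_j,\qquad \ell_j=\sqrt{g_h/h}\int\phi_y(x_j)\,a_y^*\,\dd y .
\end{equation}
A vector has \emph{order at most $n$} if it lies in the range of $\one_{[0,n]}(\mathcal N)$. Norms of operators containing $\ell$ or $\ell^*$ are always taken on vectors of order at most $n=2|\log h|^3$.

Let $R=(2\pi)^{-\nu}|\hat\phi|^2$. This function is even and $R(0)>0$. For $z=(x,\xi)$ and $\omega\in\mathbb S^{\nu-1}$, let $z^{j,\omega}$ be the point obtained by replacing $\xi_j$ with $|\xi_j|\omega$. The gain term $K$, the collision rate $\gamma$ and the collision operator $\cC$ are
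\begin{equation}\label{K.def}
\begin{gathered}
Kb(z)=\pi g\sum_{j}|\xi_j|^{\nu-2}\int_{\mathbb S^{\nu-1}}R(\xi_j-|\xi_j|\omega)\,b(z^{j,\omega})\,\dd\omega,\\
\gamma=K1,\qquad g\,\cC b=Kb-\gamma b .
\end{gathered}
\end{equation}
The operator $\cC$ is bounded on $C(\Sigma)$ and does not depend on $g$.

A small time $T>0$, depending only on $V$ and $I$, is fixed in Section~\ref{sec:field}. Put $J=(-T/2,T/2)$. Let $\Theta$ be the class of functions with compact support in $(-T,T)$ which are smooth up to $0$ on each side of $0$. For $\theta\in\Theta$ put
\[
F_\theta(\lambda)=\int\theta(t)e^{-\ii t\lambda}\,\dd t,\qquad F_\theta=F_\theta(A),\qquad\tilde\theta(t)=\overline{\theta(-t)} .
\]
Finally, let $\Pi=\one_{[-h^{-\sigma},h^{-\sigma}]}(A)$ with a small $\sigma>0$. For operators $Z=Z_h$ and $f\in C(\Sigma)$, we write $Z\simeq f$ if
\[
\limsup_{h\to0}\|(Z-b^w)\Pi\|\le\sup_\Sigma|f-b|\quad\text{for every } b\in C_c^\infty(\R^{2d}).
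\]

\begin{theorem}\label{thm:field}
If $\sigma$ is small enough, then the following hold.
\begin{enumerate}[i)]
\item $\|\ell\|=\tO(h^{-1/2})$ and $\|\langle A\rangle^{-1/2}\ell\|=\tO(1)$.
\item There is a real $\Lambda\in C(\Sigma)$ such that, for all $\theta\in\Theta$,
\[
\ell^*F_\theta\,\ell\simeq\tfrac12\big(\theta(0+)+\theta(0-)\big)\gamma+\ii\big(\theta(0+)-\theta(0-)\big)\Lambda .
\]
\item If $(t,z)\mapsto b_t(z)$ belongs to $C_c^\infty((-T,T)\times\R^{2d})$, then
\[
\ell^*\Big(\int b_t^we^{-\ii tA}\,\dd t\Big)\ell\simeq Kb_0 .
\]
\end{enumerate}
\end{theorem}

Since $F_\theta^*F_\theta=F_{\tilde\theta*\theta}$, part ii) gives
\begin{equation}\label{L2.bound}
\limsup_{h\to0}\|F_\theta\,\ell\,\Pi\|\le\|\gamma\|_\infty^{1/2}\|\theta\|_{L^2},\qquad\theta\in\Theta,\quad\supp\theta\subset J .
\end{equation}

\subsection{The two Boltzmann equations}

\begin{proposition}\label{prop:kinetic}
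Let $s=s_h\to0$. Let $\psi=\psi_h\in\Dom A$ be a bounded sequence of vectors of order at most $|\log h|^3$ such that
\begin{equation}\label{quasi}
(A+e^{-s}\ell+e^s\ell^*)\psi=o(1).
\end{equation}
\begin{enumerate}[i)]
\item We have $\|\ell^*\psi\|=\tO(1)$, $\|(1-\Pi)\psi\|=\tO(h^{\sigma/2})$ and $\|\Pi\ell^*\psi\|=O(1)$.
\item There are $c_1,g_1>0$, depending only on $V$, $I$ and $\phi$, such that for $g\ge g_1$ each semiclassical measure $\mu$ of $\psi_h$ is a sum $\mu_++\mu_-$ of non-negative measures on $\Sigma$ with
\begin{equation}\label{Boltzmann}
|\mu_\pm(\pm H_pb+g\,\cC b)|\le e^{-c_1g}\mu(\Sigma)\|b\|_\infty,\qquad b\in C^\infty(\Sigma;\R).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a priori bounds.} For $\Gamma\ge1$ we have
\[
\psi=-(A-\ii\Gamma)^{-1}\big(e^{-s}\ell\psi+e^s\ell^*\psi+\ii\Gamma\psi+o(1)\big).
\]
By Theorem~\ref{thm:field}.i), a suitable power $\Gamma$ of $|\log h|$ gives $\|\ell^*(A-\ii\Gamma)^{-1}\|\le1/4$ and $\|\ell^*(A-\ii\Gamma)^{-1}\ell\|=\tO(1)$. Applying $\ell^*$ we get $\|\ell^*\psi\|=\tO(1)$. Applying $\langle A\rangle^{1/2}$ we then get $\|\langle A\rangle^{1/2}\psi\|=\tO(1)$, which bounds $(1-\Pi)\psi$.

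Choose $\theta_0\in C_c^\infty(J)$, equal to $1$ near $0$, with $\|\gamma\|_\infty^{1/2}\|\theta_0\|_{L^2}\le1/2$. Put $\vartheta=\one_{t>0}\theta_0$ and $\zeta=-\one_{t>0}\theta_0'$. Then $\ii AF_\vartheta=1-F_\zeta$, so
\[
\psi=F_\zeta\psi-\ii F_\vartheta\big(e^{-s}\ell\psi+e^s\ell^*\psi+o(1)\big).
\]
Let $u=\Pi\ell^*\psi$ and apply $\Pi\ell^*$ to this identity. The terms $\ell^*F_\vartheta\ell(1-\Pi)\psi$ and $\ell^*F_\vartheta(1-\Pi)\ell^*\psi$ are $\tO(h^{\sigma/2})$. By \eqref{L2.bound}, $\|\Pi\ell^*F_\vartheta\|\le1/2+o(1)$, and the other terms are bounded by Theorem~\ref{thm:field}.ii). Hence $u=O(1)$, which proves i). The same estimates give, up to $o(1)$,
\begin{equation}\label{three}
\begin{aligned}
\psi&=F_\zeta\psi-\ii F_\vartheta u-\ii F_\vartheta\ell\Pi\psi,\\
u&=\Pi\ell^*(F_\zeta\psi-\ii F_\vartheta u)-\ii\Pi\ell^*F_\vartheta\ell\Pi\psi,\\
AF_\zeta\psi&=-F_\zeta u-F_\zeta\ell\Pi\psi .
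\end{aligned}
\end{equation}

\emph{Step 2: the limit space.} Pass to a subsequence defining $\mu$, and form the ultraproduct of the Hilbert spaces along a free ultrafilter. Consider the bounded sequences $(w_h)$ for which there is $m$ such that $w_h$ has order at most $|\log h|^3+m$ and $w_h=\one_{[-m,m]}(A)w_h$. Let $\cK$ be the closure of the set of their classes. The operators $e^{-\ii tA}$ induce a strongly continuous unitary group on $\cK$, whose generator we again call $A$. A bounded sequence with such a bound on the order lies in $\cK$ as soon as $Aw_h$ is bounded. Therefore the operators $b^w$ act on $\cK$ and induce a unital $*$-representation $\rep$ of $C(\Sigma)$, with
\[
e^{\ii tA}\rep(b)e^{-\ii tA}=\rep(b\circ\Phi_t).
\]

Let $\theta\in\Theta$ be supported in $J$. For any bounded sequence $(w_h)$ with the above bound on the order, $(F_\theta\ell\Pi w_h)$ lies in $\cK$. For smooth $\theta$ this follows from \eqref{L2.bound} and $AF_\theta=-\ii F_{\theta'}$, and in general by approximation in $L^2(J)$. We obtain bounded operators $L_\theta$ on $\cK$.

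Since $F_\theta(\lambda)\to0$ at infinity, the first line of \eqref{three} now shows that $\psi\in\cK$. Thus $\mu(b)=\langle\psi,\rep(b)\psi\rangle$ and $\mu(\Sigma)=\|\psi\|^2$. From now on $u$ denotes the projection of $(u_h)$ onto $\cK$. Testing \eqref{three} against $\cK$, we find
\begin{equation}\label{three.lim}
\begin{gathered}
\psi=\psi_0-\ii L_\vartheta\psi,\qquad\psi_0:=F_\zeta\psi-\ii F_\vartheta u\in\Dom A,\qquad A\psi_0=-u-L_\zeta\psi,\\
u=L_{\tilde\zeta}^*\psi-\ii L_{\tilde\vartheta}^*u+\rep(\Lambda-\tfrac\ii2\gamma)\psi .
\end{gathered}
\end{equation}

\emph{Step 3: the age of the youngest quantum.} The map $b\mapsto\rep(Kb)$ is completely positive. Let $\cK_1$ be its Stinespring space, the Hausdorff completion of $C(\Sigma)\otimes\cK$ for the form
\[
\langle b\otimes w,b'\otimes w'\rangle=\langle w,\rep(K(\bar bb'))w'\rangle .
\]
Put $\iota w=1\otimes w$ and $\rep_1(b)=b\otimes1$, so that $\iota^*\rep_1(b)\iota=\rep(Kb)$. A bounded operator $M$ commuting with $\rep$ lifts to $\widehat M=1\otimes M$ on $\cK_1$. The lift is a $*$-homomorphism, it commutes with $\rep_1$, and $\widehat M\iota=\iota M$.

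Let $\theta_1,\theta_2\in C_c^\infty(J)$ and $b\in C_c^\infty$. Egorov's theorem for the Weyl quantization gives
\[
F_{\theta_1}^*b^wF_{\theta_2}=\int b_\tau^we^{-\ii\tau A}\,\dd\tau+O(h^2),\qquad b_\tau=\int\overline{\theta_1(t)}\,\theta_2(t+\tau)\,b\circ\Phi_t\,\dd t .
\]
The error is negligible between $\ell^*$ and $\ell$. By Theorem~\ref{thm:field}.iii),
\[
L_{\theta_1}^*\rep(b)L_{\theta_2}=\int\overline{\theta_1(t)}\,\theta_2(t)\,\iota^*\rep_1(b\circ\Phi_t)\iota\,\dd t .
\]
Consequently, sending the function $t\mapsto\theta(t)\rep_1(b\circ\Phi_t)\iota w$ to $\rep(b)L_\theta w$ defines an isometry $\cV:L^2(J;\cK_1)\to\cK$. Such functions span a dense subspace, and on them one checks that
\begin{equation}\label{intertwine}
\rep(b)\cV=\cV\,\rep_1(b\circ\Phi_t),\qquad e^{-\ii\tau A}\cV f=\cV f(\cdot-\tau).
\end{equation}
The second identity holds when both $f$ and its translate are supported in $J$. Hence $A\cV f=-\ii\cV f'$ for compactly supported $f\in H^1(J;\cK_1)$. Dually, if $w\in\Dom A$, then $\cV^*w\in H^1$ and $\cV^*Aw=-\ii(\cV^*w)'$.

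Let $\cD$ be the space of sums $w=w_0+\cV f$, where $w_0\in\Dom A$ and $f$ is compactly supported in $J$ and of class $H^1$ on each side of $0$. Put
\[
A^\sharp w=Aw_0-\ii\cV f',\qquad w_\pm=(\cV^*w)(0\pm),
\]
where the derivative is taken away from $0$. This does not depend on the decomposition of $w$. Integration by parts gives
\begin{equation}\label{Green}
\ii\langle A^\sharp w,w'\rangle-\ii\langle w,A^\sharp w'\rangle=\langle w_+,w'_+\rangle-\langle w_-,w'_-\rangle,\qquad w,w'\in\cD .
\end{equation}
By \eqref{intertwine}, $L_{\tilde\theta}^*w=\iota^*(\cV^*F_\theta w)(0)$. So \eqref{three.lim} says that $\psi\in\cD$, that $\psi_-=(\cV^*\psi_0)(0)$, and that
\begin{equation}\label{junction}
A^\sharp\psi=-u,\qquad\psi_+-\psi_-=-\ii\,\iota\psi,\qquad u=\tfrac12\iota^*(\psi_++\psi_-)+\rep(\Lambda)\psi .
\end{equation}

Suppose that $M$ is bounded and self-adjoint, commutes with $\rep$, preserves $\cD$, and satisfies $(Mw)_\pm=M_\pm w_\pm$ for some operators $M_\pm$. By \eqref{junction},
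\[
-2\operatorname{Im}\langle M\psi,u\rangle=\langle\psi_+,\widehat M\psi_+\rangle-\langle\psi_-,\widehat M\psi_-\rangle .
\]
Using \eqref{Green} with $w=\psi$ and $w'=M\psi$, we arrive at the flux identity
\begin{equation}\label{flux}
\langle\psi,\ii[A^\sharp,M]\psi\rangle=\langle\psi_+,(\widehat M-M_+)\psi_+\rangle-\langle\psi_-,(\widehat M-M_-)\psi_-\rangle .
\end{equation}
It applies to $M=\rep(b)$ with $b$ real and smooth. In that case $\ii[A^\sharp,M]=\rep(H_pb)$ and $M_\pm=\rep_1(b)$.

\emph{Step 4: the splitting.} In this step the constants are independent of $g$ and $E$, and we normalize $\|\psi\|=1$. Put $\Gamma_t=\int_0^t\gamma\circ\Phi_\tau\,\dd\tau$. The rate $\gamma$ vanishes only where $\xi=0$, and no trajectory stays there, by Assumption~\ref{asm:V}.ii). By compactness, $\Gamma_{T/4}\ge c_0g$ on $\Sigma$ for some $c_0>0$. For a smooth real function $f$ on $[0,\infty)$ vanishing on $[c_0g,\infty)$, define
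\[
B_f=\cV\,\one_{t>0}\,\rep_1(f(\Gamma_t))\,\cV^* .
\]
The map $f\mapsto B_f$ is linear, and $0\le f\le1$ implies $0\le B_f\le1$. The operator $B_f$ commutes with $\rep$ and preserves $\cD$. Moreover,
\[
\ii[A^\sharp,B_f]=\rep(\gamma)B_{f'},\qquad(B_f)_+=f(0),\qquad(B_f)_-=0 .
\]
For integers $m\ge0$ with $16(m+1)\le c_0g$, choose a non-increasing $f_m$ equal to $1$ on $[0,16m]$ and to $0$ on $[16(m+1),\infty)$, with $|f_m'|\le1/8$. Then \eqref{flux} reads
\begin{equation}\label{Dm}
D_m:=\langle\iota\psi,\widehat B_{-f_m'}\iota\psi\rangle=\langle\psi_+,(1-\widehat B_{f_m})\psi_+\rangle+\langle\psi_-,\widehat B_{f_m}\psi_-\rangle .
\end{equation}
Both terms on the right are non-negative. We have $\iota\psi=\ii(\psi_+-\psi_-)$, $-8f_m'\le1-f_{m-1}$ and $-8f_m'\le f_{m+1}$. Therefore
\[
D_m\le2\langle\psi_+,\widehat B_{-f_m'}\psi_+\rangle+2\langle\psi_-,\widehat B_{-f_m'}\psi_-\rangle\le\tfrac14(D_{m-1}+D_{m+1}).
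\]
Also $D_m\le\|\iota\psi\|^2\ls g$. Iterating from the middle of the range of indices, we find $m$ with $D:=D_m\ls g\,2^{-c_0g/32}$. Put $B=B_{f_m}$ and
\[
\mu_+(b)=\langle\psi,B\rep(b)\psi\rangle,\qquad\mu_-(b)=\langle\psi,(1-B)\rep(b)\psi\rangle .
\]

By \eqref{Dm}, the vectors $(1-\widehat B)\psi_+$ and $\widehat B\psi_-$ have norm at most $D^{1/2}$. Together with \eqref{junction}, this gives $\|\psi_\pm\|\ls g^{1/2}$. Let $\|b\|_\infty\le1$ and put $Z=\widehat{\rep(b)}-\rep_1(b)$. This operator commutes with $\widehat B$, and $\iota^*Z\iota=-g\,\rep(\cC b)$. Now apply \eqref{flux} to $M=B\rep(b)$ and to $M=(1-B)\rep(b)$. Up to errors $O((gD)^{1/2})$, we get
\begin{align*}
\mu_+(H_pb)&=\langle\psi_+,Z\psi_+\rangle=\langle\iota\psi,\widehat BZ\iota\psi\rangle=-g\,\mu_+(\cC b),\\
\mu_-(H_pb)&=-\langle\psi_-,Z\psi_-\rangle=-\langle\iota\psi,(1-\widehat B)Z\iota\psi\rangle=g\,\mu_-(\cC b).
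\end{align*}
This proves \eqref{Boltzmann}.
\end{proof}

\subsection{Stability of the microcanonical measure}

\begin{proposition}\label{prop:classical}
For each $c_2>0$ there is $g_2$ such that, for $g\ge g_2$, $E\in I$, either sign, and every finite non-negative measure $\mu$ on $\Sigma_E$,
\[
\|\mu-\mu(\Sigma_E)\mu_E\|_{\rm TV}\le e^{c_2g}\sup\big\{|\mu(\pm H_pb+g\,\cC b)|:b\in C^\infty(\Sigma_E;\R),\ \|b\|_\infty\le1\big\}.
\]
\end{proposition}

\begin{proof}
The map $\xi\mapsto-\xi$ exchanges the signs, so we take $+$. Let $\mathsf T_t^g$ be the Markov semigroup generated by $H_p+g\,\cC$, and let $\bar{\mathsf T}^g_t$ be its average over $[0,t]$. The process follows $\Phi_t$ and rotates one momentum at each collision. It preserves $\mu_E$, because $\cC$ is symmetric and non-positive in $L^2(\mu_E)$. The expansion in the number of collisions shows that
\begin{equation}\label{compare}
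\mathsf T_t^g\ge e^{-C_0gt}\,\mathsf T_t^1,\qquad g\ge1 .
\end{equation}
Since $R(0)>0$, all small rotations of a non-zero momentum have positive density. Let $\Omega=\{z\in\Sigma_E:\xi_j\ne0\text{ for all }j\}$. This set has full measure, and it is connected because it fibers over $\{V<E\}$ with connected fibers.

\emph{Step 1: the flow and small rotations lead from any point to $\Omega$ in arbitrarily short time.} Among the points reachable in time less than $\tau$, choose one with the largest number of non-zero momenta. At least one momentum $\xi_j$ is non-zero, since $E$ is a regular value. Suppose that $\xi_k=0$. By maximality, $\xi_k(t)=0$ for small $t\geq0$, and differentiating twice gives $\sum_lV_{kl}\xi_l=0$. The same holds after any small rotation of $\xi_j$. This contradicts the invertibility of $V_{kj}$.

\emph{Step 2: $H_p$ and the infinitesimal rotations generate a Lie algebra of full rank on $\Omega$.} Use the coordinates $x$, $e_j=|\xi_j|^2$ and $\omega_j=\xi_j/|\xi_j|$. The rotations span the $\omega$-directions. Modulo these directions,
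\[
H_p=2\sum_j\xi_j\cdot X_j,\qquad X_j=\nabla_{x_j}-(\nabla_{x_j}V)\,\partial_{e_j}.
\]
Repeated brackets with the rotations of $\xi_j$ span all components of $X_j$. The brackets of the components of $X_j$ and $X_k$ are the entries of $V_{jk}$ times $\partial_{e_j}-\partial_{e_k}$. Altogether these fields span the tangent space of $\Sigma_E$.

\emph{Step 3: local minorization.} Fix $\tau>0$ and $z\in p^{-1}(I)$. Krener's theorem \cite{Krener} states that, for a family of vector fields whose Lie algebra has full rank, some composition of their flows is a submersion, as a function of the flow times, at arbitrarily small positive times. By Steps 1 and 2, the process therefore has a path from $z$, of duration less than $\tau$, at which the endpoint is a submersive function of the flight times and the outgoing directions. After a small perturbation all flight times are positive, and these parameters then have a positive continuous density near the path. The implicit function theorem, with the starting point as a parameter, gives a neighborhood $U$ of $z$ in $\R^{2d}$, an open set $U'$ and $\alpha>0$ such that
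\begin{equation}\label{minor}
\bar{\mathsf T}_\tau^1(z',\cdot)\ge\alpha\one_{U'}\mu_{p(z')},\qquad\mu_{p(z')}(U')\ge\alpha,\qquad z'\in U .
\end{equation}

\emph{Step 4: global minorization.} Fix $E_0\in I$ and cover $\Sigma_{E_0}$ by finitely many such sets $U_i$ centered on it. They also cover $\Sigma_E$ for $E$ near $E_0$. Start the process from the normalized restriction of $\mu_E$ to $U_i'$, and let $f\mu_E$ be its law averaged over the times $[0,g^2]$. Then $0\le f\le1/\alpha$ and $\|(-H_p+g\,\cC)f\|_{L^2}\ls g^{-2}$. Pairing with $f$ yields
\[
\|\cC f\|_{L^2}\ls g^{-3/2},\qquad\|H_pf\|_{L^2}\ls g^{-1/2}.
\]
As $(g,E)\to(\infty,E_0)$, each weak limit of $f\mu_E$ thus has a bounded density annihilated by $H_p$ and by $\cC$. The Dirichlet form of $\cC$ vanishes on this density, so it is invariant under rotations. By Step 2 it is constant.

Hence $f\mu_E$ gives mass at least $\mu_{E_0}(U_1)/2$ to $U_1$ when $g$ is large and $E$ is near $E_0$. By \eqref{compare} and \eqref{minor}, all transition probabilities of $\mathsf Q=\bar{\mathsf T}_\tau^g\,\bar{\mathsf T}_{g^2}^g\,\bar{\mathsf T}_\tau^g$ then dominate one common measure, of mass at least $\alpha_\tau e^{-2C_0g\tau}$. By compactness of $I$, this holds for all $E\in I$ and all large $g$, with $\alpha_\tau>0$ depending only on $\tau$. Doeblin's contraction argument gives
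\[
\|\mu-\mu(\Sigma_E)\mu_E\|_{\rm TV}\le\alpha_\tau^{-1}e^{2C_0g\tau}\|\mu-\mu\mathsf Q\|_{\rm TV}.
\]
Smooth functions form a core for the generator on $C(\Sigma_E)$. So the last norm is at most $g^2+2\tau$ times the supremum in the statement. It remains to choose $2C_0\tau<c_2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{subsec:final}

Combine Propositions~\ref{prop:kinetic} and \ref{prop:classical} with $c_2=c_1/2$. We obtain $C,c>0$ such that every measure $\mu$ arising from \eqref{quasi} satisfies
\begin{equation}\label{det.bound}
|\mu(b)-\mu(\Sigma)\mu_E(b)|\le\beta\,\mu(\Sigma),\qquad\beta:=Ce^{-cg}\|b\|_\infty .
\end{equation}
For bounded $g$ this is trivial once $C$ is large. We show that a failure of the theorem with these constants would contradict \eqref{det.bound}. In this section $V$ and $P$ are the original potential and operator.

\emph{Localization.} By Sobolev embedding on unit cubes and Gaussian moment bounds, the event
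\[
\sqrt{gh}\,|W(y/h)|\le h^{1/4}\langle y\rangle^{\alpha_0}\quad\text{for all } y\in\R^\nu
\]
has probability $1-O(h^\infty)$. We work on this event, where the random term of \eqref{P.def} is $O(h^{1/4})(1+|V|)$. For $\operatorname{Re}z\le E_1$ and every $m$,
\begin{equation}\label{Agmon}
\|w\|_{H_h^1(V>E_1+1)}\ls h^m\|w\|+\|(P-z)w\|_{L^2(V>E_1+1/2)} .
\end{equation}
This follows by computing $\operatorname{Re}\langle f^2w,(P-z)w\rangle$ for $m$ nested cutoffs $f$, which are functions of $V$ supported where $V>E_1+1/2$. Let $\chi_1\in C_c^\infty(\{V<E_1+2\})$ equal $1$ near $\{V\le E_1+1\}$.

\emph{A bad vector.} Suppose that the theorem fails for some $b,G,M,\eps$. Then there are sequences $h\to0$, $\eta_h\to0$ and $g_h\in[1,G]$ for which \eqref{main.est} fails with probability greater than $h^M$. Discretize $I$ with mesh $h^2$, pass to a subsequence, and replace $b$ by $-b$ if necessary. We find non-random $E_h\to E$ and $g_h\to g$, and events of probability at least $h^{M+3}$, on which some unit vector $w$ satisfies
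\[
\|(P-E_h)w\|\le(\eta_h+h)h,\qquad\langle w,(b^w-\mu_E(b))w\rangle\ge\beta+\tfrac34\eps .
\]
By \eqref{Agmon}, $w=\chi_1w+o(1)$ and $(P_0-E)\chi_1w=o(1)$. Hence $\langle w,b_0^ww\rangle\ge\beta+\eps/2$, where $b_0\in C_c^\infty(\{p<E_1+1/4\})$ is real and equals $b-\mu_E(b)$ near $\Sigma$.

\emph{An exact equation that records the bias.} Put
\[
s=1/|\log h|,\qquad\eta=(\eta_h+s)^{1/2},\qquad Y=(P-E_h)/(\eta h).
\]
Then $Yw=o(1)$. So the lowest eigenvalue $-\lambda$ of $Y^2-b_0^w$ satisfies $\beta+\eps/3\le\lambda\ls1$. Choose a normalized eigenvector $\psi_1$ measurably, and let $\psi_2=Y\psi_1$. Then $\|\psi_2\|\ls1$ and
\begin{equation}\label{pencil}
Y\psi_1=\psi_2,\qquad Y\psi_2=(b_0^w-\lambda)\psi_1 .
\end{equation}
We have $(Y\mp\ii\sqrt\lambda)(\psi_2\pm\ii\sqrt\lambda\,\psi_1)=b_0^w\psi_1$. By \eqref{Agmon}, both $\psi_i$ are therefore $O(h^\infty)$ in $H_h^1(V>E_1+1)$. Replace $\psi_i$ by $\chi_1\psi_i$. Then \eqref{pencil} holds up to $O(h^\infty)$, with the modified potential in place of $V$.

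\emph{Reduction to low order.} The function $\psi_1$ is supported in a fixed cube and $\|h\nabla\psi_1\|\ls1$. So one of $O(h^{-d})$ normalized Fourier modes $e$ of the cube satisfies $|\langle e,\psi_1\rangle|\gs h^{d/2}$. Let $L=M+2d+5$. By the pigeonhole principle, there is an event $\mathcal E$ of probability $q\gs h^{M+3+d+L}$ on which $e$ is fixed and $|\lambda-\lambda_h|\le h^L$, with a non-random $\lambda_h$. Multiply both $\psi_i$ by a common phase so that $\langle e,\psi_1\rangle>0$.

The random vectors $\one_{\mathcal E}\psi_i$ solve \eqref{pencil}, with $\lambda_h$ in place of $\lambda$, up to an error $O(h^Lq^{1/2})$ in mean square. Apply the contraction $e^{-s\mathcal N}$, which satisfies
\[
e^{-s\mathcal N}(\ell+\ell^*)=(e^{-s}\ell+e^s\ell^*)e^{-s\mathcal N}.
\]
It preserves expectations, so $\|e^{-s\mathcal N}\one_{\mathcal E}\psi_1\|\gs qh^{d/2}$. After we normalize the pair, the error is $O(h^{L-d/2}q^{-1/2})=O(h)$. The normalizing factor is polynomial in $1/h$, while $e^{-s|\log h|^3}=O(h^\infty)$. We can therefore discard the components of order above $|\log h|^3$, at a cost $O(h^\infty)$ in the equations.

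With $H_s=A+e^{-s}\ell+e^s\ell^*$, we have found vectors of order at most $|\log h|^3$ such that $\|\Psi_1\|^2+\|\Psi_2\|^2=1$ and
\[
H_s\Psi_1=\eta\Psi_2+O(h),\qquad H_s\Psi_2=\eta(b_0^w-\lambda_h)\Psi_1+O(h).
\]

\emph{Conclusion.} Both vectors satisfy \eqref{quasi}. By Proposition~\ref{prop:kinetic}.i),
\[
\langle\Psi_2,H_s\Psi_1\rangle-\langle H_s\Psi_2,\Psi_1\rangle=2\sinh s\,\big(\langle\Psi_2,\ell^*\Psi_1\rangle-\langle\ell^*\Psi_2,\Psi_1\rangle\big)=O(s).
\]
Since $s=o(\eta)$, it follows that
\[
\|\Psi_2\|^2=\langle\Psi_1,(b_0^w-\lambda_h)\Psi_1\rangle+o(1).
\]
In particular, $\|\Psi_1\|$ stays away from zero. A semiclassical measure $\mu$ of $\Psi_1$ thus has $\mu(\Sigma)>0$ and $\mu(b_0)\ge(\beta+\eps/3)\mu(\Sigma)$. This contradicts \eqref{det.bound}. \qed

\section{Estimates for the random field}\label{sec:field}

We now prove Theorem~\ref{thm:field}. Constants may depend on an upper bound for $g_h$. Let $\cU=\{p<E_1+\delta_0\}$, with $\delta_0>0$ so small that Assumption~\ref{asm:V}.iii) persists on $\overline\cU$. Let $\chi_0\in C_c^\infty(\cU)$ be a function of $p$ which equals $1$ near $\{p\le E_1\}$.

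\begin{lemma}\label{lem:T}
There is $T\in(0,1)$ such that the following hold for $0<|t|\le T$.
\begin{enumerate}[i)]
\item If $z=(x,\xi)\in\cU$ and $j\ne k$, then $|x_k(t,z)-x_j|\gs1$.
\item If $z,z'\in\cU$ differ only in the momentum $\xi_j$, then for \emph{every} $k$
\[
|x_k(t,z)-x_k(t,z')|\gs|t|^3|\xi_j-\xi_j'| .
\]
\item For each $j$, the kernel of $e^{-\ii tA}$ in $(x_j,x_j')$, viewed as an operator in the remaining variables, has norm $\ls(h|t|)^{-\nu/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part i) follows by continuity. The variational equation gives $\partial_{\xi_j}x_j(t)=2t\,\mathrm{Id}+O(t^3)$ and, for $k\ne j$, $\partial_{\xi_j}x_k(t)=-\frac23t^3V_{kj}(x)+O(t^4)$. Integrating along the segment from $z$ to $z'$ proves ii).

By Fujiwara's theorem \cite{Fujiwara}, if the derivatives of $V$ of order at least two are bounded, then for small $|t|$ the kernel of $e^{-\ii tP_0/h}$ is
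\[
(4\pi\ii ht)^{-d/2}\exp\Big(\frac\ii{ht}\Big(\frac{|x-x'|^2}4+t^2\varphi(t,x,x')\Big)\Big)\,a(t,x,x';h).
\]
Here all spatial derivatives of $a$, and those of $\varphi$ of order at least two, are uniformly bounded. Freeze $x_j$ and $x_j'$. In the other $d-\nu$ variables we have an oscillatory integral operator whose mixed Hessian is $-\frac12\mathrm{Id}+O(t^2)$. By the $L^2$ bound of Asada and Fujiwara \cite{AF} for uniformly non-degenerate phases, its norm is $O((h|t|)^{(d-\nu)/2})$. This gives iii).
\end{proof}

For a bounded operator $B$ on $L^2(\R^d)$, the commutation relations give $\ell_k^*B\ell_j=S_{kj}(B)+X_{kj}(B)$, where
\begin{align*}
S_{kj}(B)&=\frac{g_h}h\int\phi_y(x_k)B\phi_y(x_j)\,\dd y,\\
X_{kj}(B)&=\frac{g_h}h\iint\phi_y(x_k)B\phi_{y'}(x_j)\,a_{y'}^*a_y\,\dd y\,\dd y' .
\end{align*}
In $X_{kj}$, particle $j$ creates a quantum and particle $k$ absorbs an older one. We shall show that only the terms $S_j:=S_{jj}$ survive in the limit. The map $S_j$ is positive, it satisfies $\|S_j(B)\|\ls h^{-1}\|B\|$, and
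\begin{equation}\label{S.Fourier}
S_j(B)=\frac{g_h}h\int R(q)\,e^{\ii q\cdot x_j/h}Be^{-\ii q\cdot x_j/h}\,\dd q .
\end{equation}

If an operator $C$ is the integral of the unitaries $e^{\ii(\alpha\cdot x+\beta\cdot hD)}$ against a finite measure, we denote the total variation of that measure by $\|C\|_\cW$. This norm is submultiplicative. It satisfies $\|b^w\|_\cW\ls\|\hat b\|_{L^1}$, and $\|\chi(hD_{x_j}/v)\|_\cW\ls1$ for all $v>0$. Put $\Pi_\alpha=\one_{[\alpha,\alpha+1)}(A)$. Fix $\theta_*\in C_c^\infty(J)$ such that $\rho(\lambda):=|F_{\theta_*}(\lambda)|^2\ge1$ on $[-1,1]$.

\begin{lemma}\label{lem:Kato}
Uniformly in $|t|\le T$, $h\le v\le1$, $\alpha\in\R$ and $y\in\R^\nu$,
\begin{gather}
\|S_j(Ce^{-\ii tA}C')\|\ls h^{-1}\langle t/h\rangle^{-3/2}\|C\|_\cW\|C'\|_\cW,\label{disp}\\
\|S_j(C\langle A\rangle^{-1}C^*)\|\ls|\log h|\,\|C\|_\cW^2,\label{Kato}\\
\|S_j(C_v\langle A\rangle^{-1}C_v^*)\|\ls v\,|\log h|\,\|C\|_\cW^2,\qquad C_v=\chi(hD_{x_j}/v)\,C,\label{slow}\\
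\|\chi((x_j-y)/h^{3/4})\,\Pi_\alpha\|\ls h^{1/4}.\label{sojourn}
\end{gather}
\end{lemma}
\begin{proof}
The map $S_j$ multiplies the kernel in $(x_j,x_j')$ by a function of size $O(h^{-1})$ supported in $|x_j-x_j'|\ls h$. By Schur's test, $\|S_j(B)\|$ is bounded by $O(h^{\nu-1})$ times the supremum of the norm of that kernel. Phase space translations preserve this supremum. So Lemma~\ref{lem:T}.iii), together with the trivial bound, gives \eqref{disp}.

Integrating in $t$, we get $\|S_j(C\rho(A-m)C^*)\|\ls\|C\|_\cW^2$ for all real $m$. Now \eqref{Kato} follows from
\[
\langle\lambda\rangle^{-1}\ls h^2+\sum_{m\in\mathbb Z,\ |m|\le h^{-2}}\langle m\rangle^{-1}\rho(\lambda-m).
\]
By the Cauchy--Schwarz inequality, the kernel of $C_ve^{-\ii tA}C_v^*$ is also $O((v/h)^\nu\|C\|^2)$. Since $h^{-1}\int\min\{v^\nu,(h/|t|)^{\nu/2}\}\,\dd t\ls v^{\nu-2}\le v$, the same argument gives \eqref{slow}. Finally, let $f$ be the cutoff in \eqref{sojourn}. Lemma~\ref{lem:T}.iii) gives
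\[
\|f\Pi_\alpha\|^2\le\|f\rho(A-\alpha)f\|\ls\int\min\{1,(h^{1/2}/|t|)^{\nu/2}\}\,\dd t\ls h^{1/2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:golden}
Let $\theta\in\Theta$, $|E'-E|\le1$ and $h\le\kappa\le\delta\le1$. Let each of $b,b'$ be either the constant $1$, or a symbol supported in a fixed compact set whose derivatives of order $m$ are $O(\delta^{-m})$. Then, for some $M_0=M_0(d)$,
\[
\Big\|S_j\Big(b^wF_\theta\Big(\frac{P_0-E'}h\Big)b'^w\Big)-Q^w\Big\|\ls\delta^{-4d-2}\kappa^{1/2}+h\kappa^{-M_0},
\]
where, with $z_q$ obtained from $z$ by replacing $\xi_j$ with $\xi_j-q$,
\begin{equation}\label{Q.def}
Q(z)=g_h\int R(q)\,(bb')(z_q)\Big(\frac{\theta(0+)}{\kappa+\ii(p(z_q)-E')}+\frac{\theta(0-)}{\kappa-\ii(p(z_q)-E')}\Big)\dd q .
\end{equation}
\end{lemma}
\begin{proof}
Replace $\theta(t)$ by $\theta(0\pm)e^{-\kappa|t|/h}$ for $\pm t>0$. We have $\|b^w\|_\cW,\|b'^w\|_\cW\ls\delta^{-2d-1}$. By \eqref{disp}, the change on $|t|\le T$ costs at most a constant times
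\[
\delta^{-4d-2}\int\min\{1,\kappa|t|/h\}\,h^{-1}\langle t/h\rangle^{-3/2}\,\dd t\ls\delta^{-4d-2}\kappa^{1/2}.
\]
The times $|t|>T$ contribute $O(\kappa^{-1}e^{-\kappa T/h})=O(h\kappa^{-2})$. The two new time integrals are $h\theta(0\pm)(\kappa\pm\ii(P_0-E'))^{-1}$. The symbolic calculus and \eqref{S.Fourier} now give \eqref{Q.def} with an error $O(h\kappa^{-M_0})$.
\end{proof}

In the next two lemmas we use the parameters
\[
v=h^{4\sigma},\qquad r=v^3,\qquad\delta=v^{20},\qquad\kappa=\delta^{8d+6}.
\]
We take $\sigma$ so small that the finitely many errors of the form $h^{1/4}\kappa^{-O(1)}$ below are $O(v)$. Fix $k$. For $y\in\R^\nu$, the set of points from which particle $k$ passes through $y$, and does so not too slowly, is
\[
\mathcal T_y=\{z\in\supp\chi_0:\ |x_k(t,z)-y|\le2\delta\text{ and }|\xi_k(t,z)|\ge v\text{ for some }|t|\le T\}.
\]
By mollification we obtain a symbol $0\le\tau_y\le1$ which equals $1$ on the $\delta$-neighborhood of $\mathcal T_y$, is supported in its $3\delta$-neighborhood, and has derivatives of order $m$ of size $O(\delta^{-m})$. The following lemma says that a collision of any particle rarely leads into this set. This is where the interaction is essential.

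\begin{lemma}\label{lem:tube}
Uniformly in $j$, $y$, $|\alpha|\le h^{-1/2}$ and $|m|\le3\kappa/h$,
\[
\|\Pi_\alpha S_j(\tau_y^w\rho(A-m)\tau_y^w)\Pi_\alpha\|\ls v .
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:golden} with $E'=E_h+hm$, the non-negative operator $S=S_j(\tau_y^w\rho(A-m)\tau_y^w)$ equals $Q^w+O(v)$, where $Q\ge0$. A vector $w$ in the range of $\Pi_\alpha$ can be written as $F_{\theta_*}(A-\alpha)w'$, with $w'$ in the same range and $\|w'\|\le\|w\|$. By the Cauchy--Schwarz inequality,
\[
\langle w,Sw\rangle\ls\int_J\langle e^{-\ii tA}w',Se^{-\ii tA}w'\rangle\,\dd t .
\]
We have $w'=\chi(2(P_0-E_h)/\kappa)w'$. By Egorov's theorem and the sharp G\aa rding inequality, it suffices to prove that
\begin{equation}\label{Q.average}
\int_JQ(\Phi_tz)\,\dd t\ls v\qquad\text{if }|p(z)-E_h|\le\kappa .
\end{equation}

For such $z$, let $\mathcal A(\varrho)$ be the area of the set of $\xi_j'$ with $|\xi_j'|=\varrho$ for which the point $z'$, obtained from $z$ by replacing $\xi_j$ with $\xi_j'$, lies in $\supp\tau_y$. It vanishes for large $\varrho$, and $\mathcal A(\varrho)/\varrho\ls\varrho^{\nu-2}$. In polar coordinates,
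\[
Q(z)\ls\int_0^\infty\frac\kappa{\kappa^2+(\varrho^2-|\xi_j|^2)^2}\,\frac{\mathcal A(\varrho)}\varrho\,\dd(\varrho^2).
\]
The ranges $\varrho\le v$ and $|\varrho^2-|\xi_j|^2|\ge\kappa^{1/2}$ contribute $O(v)$. In the remaining range, $|\xi_k'|=|\xi_k|+O(\kappa^{1/4})$. If $z'\in\supp\tau_y$, then for some $|t|\le T$
\[
|x_k(t,z')-y|\ls\delta,\qquad|\xi_k(t,z')|\ge v/2 .
\]

Suppose first that $|t|\ge r$. Round $t$ to a grid of mesh $\delta$ in $\{r\le|t|\le T\}$. By Lemma~\ref{lem:T}.ii), each of the $O(1/\delta)$ grid times confines $\xi_j'$ to a set of diameter $O(\delta/r^3)$. Since $\nu-1\ge2$, these sets meet a sphere in total area $O(\delta/r^6)$. They contribute $O(\delta/(r^6v))=O(v)$ to $Q(z)$.

If $|t|<r$, then $z$ belongs to $\mathcal Z=\{|x_k-y|\le C_1r,\ |\xi_k|\ge v/4\}$, for a suitable constant $C_1$. We conclude that $Q(z)\ls v+\one_{\mathcal Z}(z)$.

During a time interval whose length is a small multiple of $v$, the momentum $\xi_k$ changes by at most $v/8$. So a trajectory spends a time $O(r/v)$ of each such interval in $\mathcal Z$. Its total time in $\mathcal Z$ is $O(r/v^2)=O(v)$, which proves \eqref{Q.average}.
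\end{proof}

\begin{lemma}\label{lem:exchange}
Let $B=b^wF_\theta$, where $\theta\in\Theta$ and either $b=1$ or $b\in C_c^\infty(\R^{2d})$. Then, uniformly in $|\alpha|\le h^{-1/2}$,
\[
\Big\|\Big(\ell^*B\ell-\sum_jS_j(B)\Big)\Pi_\alpha\Big\|=\tO(v^{1/2}).
\]
For fixed supports, the constant depends on finitely many derivatives of $b$ and $\theta$.
\end{lemma}
\begin{proof}
Let $\one_y$ be the indicator function of $\supp\phi_y$. Suppose that $\one_y(x_k)B=\one_y(x_k)\sum_iB_i'B''_{i,y}$, with a finite sum. Apply the Cauchy--Schwarz inequality to
\[
\langle w',X_{kj}(B)\Pi_\alpha w\rangle=\frac{g_h}h\sum_i\iint\big\langle B_i'^*\phi_y(x_k)a_{y'}w',\,B_{i,y}''\phi_{y'}(x_j)\Pi_\alpha a_yw\big\rangle\,\dd y\,\dd y' .
\]
Since $\int\|a_yw\|^2\,\dd y\le n\|w\|^2$, we get
\begin{equation}\label{CS}
\|X_{kj}(B)\Pi_\alpha\|\le n\sum_i\|S_k(B_i'B_i'^*)\|^{1/2}\sup_y\|\Pi_\alpha S_j(B_{i,y}''^*B_{i,y}'')\Pi_\alpha\|^{1/2}.
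\end{equation}
Choose a cutoff $\chi_2(x)$, equal to $1$ near $\{V\le E_1\}$, on whose support the particles stay apart. Then $\Pi_\alpha=\chi_2\Pi_\alpha+O(h^\infty)$, and in the same way
\begin{equation}\label{CS2}
\|S_{kj}(B)\Pi_\alpha\|\ls h^{-1}\sup_y\|\one_y(x_k)B\one_y(x_j)\chi_2\|+O(h^\infty).
\end{equation}
We must estimate all $X_{kj}$, and $S_{kj}$ for $k\ne j$. Split $F_\theta=F_1+F_2$, with $F_1(\lambda)=F_\theta(\lambda)\chi(h\lambda/\kappa)$.

\emph{The part away from the energy shell.} The $m$-th derivative of $F_\theta(\lambda)$ is $O(\langle\lambda\rangle^{-1-m})$. So $F_2(A)=hG(P_0-E_h)$, where $|G^{(m)}(e)|\ls(\kappa+|e|)^{-1-m}$. Put $B_2=b^wF_2(A)$ and $f_y=\chi((x_k-y)/h^{3/4})$. The Helffer--Sj\"ostrand formula gives
\[
\|B_2\|\ls h/\kappa,\qquad\|[f_y,B_2]\|\ls h\cdot h^{1/4}\kappa^{-O(1)}.
\]
We have $\one_y(x_k)B_2=\one_y(x_k)(B_2f_y+[f_y,B_2])$. Use \eqref{CS} with $B_i'=1$. Since $f_y$ commutes with $\phi_{y'}(x_j)$, the bound \eqref{sojourn} yields
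\[
\|X_{kj}(B_2)\Pi_\alpha\|\ls n\big(\kappa^{-1}\sup_y\|f_y\Pi_\alpha\|+h^{1/4}\kappa^{-O(1)}\big)=\tO(v).
\]
If $k\ne j$, then $f_y\one_y(x_j)\chi_2=0$. So \eqref{CS2} gives $\|S_{kj}(B_2)\Pi_\alpha\|\ls v$.

\emph{The part near the energy shell.} Up to $O(h^\infty)$, we may replace $b$ by $b\chi_0$ in $B_1=b^wF_1(A)$. Up to the same error, $F_1(A)$ is an integral of $e^{-\ii tA}$ over $|t|\le T$ against a bounded function. Indeed, the cutoff convolves $\theta$ with a Schwartz kernel of width $h/\kappa$. For $k\ne j$, Egorov's theorem and Lemma~\ref{lem:T}.i) give $\one_y(x_k)B_1\one_y(x_j)=O(h^\infty)$, which disposes of $S_{kj}(B_1)$.

Write $\chi_v=\chi(hD_{x_k}/v)$ and $F_3(\lambda)=\langle\lambda\rangle^{1/2}F_1(\lambda)$. By Egorov's theorem and the definition of $\mathcal T_y$,
\[
\chi((x_k-y)/\delta)\,(1-\chi_v)B_1(1-\tau_y^w)=O(h^\infty).
\]
Hence, up to a term whose contribution to \eqref{CS} is $O(h^\infty)$,
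\begin{align*}
\one_y(x_k)B_1={}&\one_y(x_k)\big[\chi_vb^w\langle A\rangle^{-1/2}\big]F_3(A)\\
&+\one_y(x_k)\big[(1-\chi_v)b^w\langle A\rangle^{-1/2}\big]F_3(A)\tau_y^w .
\end{align*}
We apply \eqref{CS} with the brackets as $B_1'$ and $B_2'$. Note that
\[
|F_3(\lambda)|^2\ls\langle\lambda\rangle^{-1}\one_{|\lambda|\le2\kappa/h}\ls\sum_{m\in\mathbb Z,\ |m|\le3\kappa/h}\langle m\rangle^{-1}\rho(\lambda-m).
\]
For the first summand, the two factors in \eqref{CS} are $\tO(v^{1/2})$ by \eqref{slow} and $\tO(1)$ by \eqref{Kato}. For the second, they are $\tO(1)$ by \eqref{Kato} and $\tO(v^{1/2})$ by Lemma~\ref{lem:tube}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:field}]
The Cauchy--Schwarz inequality gives $\|B\ell_j\|^2\le(n+1)\|S_j(B^*B)\|$. Together with \eqref{Kato}, this proves i).

The projection $\Pi$ is covered by $O(h^{-\sigma})$ of the projections $\Pi_\alpha$, and $v^{1/2}=h^{2\sigma}$. So, for $B$ as in Lemma~\ref{lem:exchange},
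\[
\ell^*B\ell\,\Pi=\sum_jS_j(B)\Pi+\tO(h^\sigma).
\]
Apply Lemma~\ref{lem:golden} with $b'=1$, $\delta=1$, $E'=E_h$ and a \emph{fixed} $\kappa$. Let $h\to0$ and then $\kappa\to0$.

The fractions in \eqref{Q.def} are integrals of $e^{-\kappa|\tau|}e^{-\ii\tau(p(z_q)-E)}$ over the half-lines $\pm\tau>0$. The phase is quadratic in $q$, so the $q$-integral is $O(\langle\tau\rangle^{-\nu/2})$, uniformly on $\Sigma$. Hence $Q$ converges uniformly on $\Sigma$ to a continuous function as $\kappa\to0$. The real part of $(\kappa\pm\ii e)^{-1}$ tends to $\pi\delta(e)$. In polar coordinates, and after summation over $j$, it produces $\frac12(\theta(0+)+\theta(0-))Kb$. The imaginary part comes with the factor $\theta(0+)-\theta(0-)$, and for $b=1$ it defines $\Lambda$.

This proves ii), and also iii) for products $b_t=\theta(t)b$. A Fourier expansion in $t$ writes a general $b_t$ as a rapidly convergent sum of such products with fixed supports.
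\end{proof}

\section{Comparison with existing results}\label{sec:discussion}

\subsection{Quantum ergodicity}
The semiclassical quantum ergodicity theorem of Helffer, Martinez and Robert \cite{HMR} goes back to Shnirelman, Zelditch and Colin de Verdi\`ere. It assumes that the flow on $\Sigma_E$ is ergodic and allows an exceptional set of eigenfunctions. Such exceptions do occur for ergodic systems \cite{Hassell}, and the flow of \eqref{Coulomb} is not ergodic.

Statements about all eigenfunctions are known in one dimension \cite{MSV}, for Hecke eigenfunctions on arithmetic surfaces \cite{Lindenstrauss}, for certain magnetic Laplacians on the two-torus \cite{MR}, and for non-local perturbations of the Dirichlet Laplacian \cite{CG}. The closest result is that of Yang and Yin \cite{YY}. They prove delocalization and quantum unique ergodicity of bulk eigenvectors for the one-particle Anderson model on a discrete torus of side $L$ in dimension at least three, with disorder between $L^{-1/2+\eps}$ and $L^{-\eps}$. In our notation this means that $g$ is a power of $1/h$, a range that we do not reach.

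The new feature of Theorem~\ref{thm:main} is that it treats interacting particles, on the whole energy surface and including the turning points. The disorder has only about $h^{-\nu}$ relevant degrees of freedom, against $h^{-\nu N}$ states, and by itself it cannot exchange energy between the particles.

\subsection{Eigenstate thermalization}
The hypothesis was formulated by Deutsch \cite{Deutsch} and, for a semiclassical gas, by Srednicki \cite{Srednicki}. It has been proved for Wigner matrices \cite{CES}. We are not aware of an earlier proof of its strong form for a continuum many-body Schr\"odinger operator with a non-random pair interaction. The version with fixed $h$ and $N\to\infty$ is a different problem, on which the present paper says nothing.

\subsection{Kinetic limits and Fock space methods}
For one particle, the linear Boltzmann equation was derived by Spohn \cite{Spohn} and by Erd\H os and Yau \cite{EY}. Their initial states are independent of the disorder, which excludes eigenfunctions. Breteaux \cite{Breteaux} treated that problem, with a renewed potential, using the Fock representation and dispersion in dimension at least three. Relations of free type between creation operators in weak coupling limits appear in \cite{ALV}.

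Bandeira, Kunisky, Nizi\'c-Nikolac, Pesenti and Wang \cite{BKNPW} bound norms of Gaussian matrices on low-order subspaces of Fock space. Their parameter $\kappa(X)$ measures the analogue of our term $X_{kj}$. Creation operators that satisfy Cuntz relations in an ultrapower are used in \cite{Shlyakhtenko}. The isometry $\cV$ is a local translation representation in the sense of Lax and Phillips \cite{LP}. The route from a bracket condition to the minorization \eqref{minor} follows \cite{BH,BLMZ}.

\end{document}
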